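\documentclass{article}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\h{{\mathfrak h}}
\def\A{{\mathcal A}}
\def\ad{{\rm ad}\,}
\def\End{{\rm End}}
\def\tr{{\rm tr}\,}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pr{\noindent{\it Proof. }}
\def\qed{$\ \ \Box$ \vskip 0.2cm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The Galois group of exponential integrals of a polynomial\\ and the distribution of Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a polynomial $f$ of degree $n$, the integrals $\int e^{-\lambda f}dQ$, $Q\in\C[x]$, satisfy a linear differential system of order $n-1$ in $\lambda$. Its Galois group is the analogue of the monodromy group of the Weyl sums $\sum_x e^{2\pi i af(x)/p}$, which Katz computed under genericity assumptions on the critical values of $f$. In this paper we make no such assumptions. We show that for any $f$ the semisimple part of the Galois group acts on each irreducible summand of dimension at least two as $SL$, $Sp$, $SO$, $G_2$, or $Spin_7$. If $f$ is indecomposable and is neither a power nor a Chebyshev polynomial, we show that it is $Sp_{n-1}$ when $f$ is odd up to shifts, and $SL_{n-1}$ otherwise. We deduce the Sato--Tate law for the absolute values of the Weyl sums of all such $f$.
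\end{abstract}

\section{Introduction}

Let $f$ be a complex polynomial of degree $n\geq 2$, and let
\be\label{int} \int_\gamma e^{-\lambda f(x)}\,dQ(x),\ \ \ Q\in\C[x],\ee
be its exponential integrals, taken over contours whose ends go to infinity in directions where the integrand decays. Such contours span a space $V$ of dimension $n-1$, and the integrals satisfy a linear differential system of order $n-1$ in $\lambda$. Denote by $G_f\subset GL(V)$ the Galois group of this system over $\C(\lambda)$.

If $\gamma$ is replaced by a segment, \eqref{int} becomes the generating function of the moments $\int f^idQ$. The question of when it vanishes is the ``polynomial moment problem'', solved by Pakovich and Muzychuk \cite{pm}. Their theory accounts for the linear relations between the functions \eqref{int}. To find $G_f$ is to find all algebraic relations between them.

The problem has an arithmetic counterpart. For $f\in\Z[x]$ and a prime $p$, set
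$$S(a;p)=\frac1{\sqrt p}\sum_{x\in\F_p}e^{2\pi i af(x)/p},\ \ \ a\in\F_p^*.$$
By Deligne's theorem \cite{weil}, the distribution of these sums as $a$ varies is governed by the monodromy group of an $\ell$-adic sheaf of rank $n-1$. Katz (\cite{esde}, \S 7.10) computed this group when $f'$ has simple zeros and the critical values are distinct and satisfy no unforced relations $t_1+t_2=t_3+t_4$. The results of Fouvry and Michel \cite{fm}, and the finer results of Kowalski and Soundararajan \cite{ks}, rest on such assumptions. For a general $f$, it is shown in \cite{ks} that the mean value of $|S(a;p)|^4$ either tends to $2$, or is at least $3+O(p^{-1/2})$ for a positive proportion of primes. The same paper raises the question of extending consequences of Katz's theorem to all indecomposable polynomials. The obstacle is that Katz's argument needs a large torus, supplied by the critical values, whereas an indecomposable polynomial of large degree may have just two critical values.

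In this paper we remove the genericity assumptions. Write $G_f'$ for the commutator subgroup of the identity component of $G_f$. We will see that $V$ is a direct sum of irreducible $G_f$-modules. Our main results are the following.

\begin{theorem}\label{t1} Let $f$ be any complex polynomial. On every irreducible summand of $V$ of dimension $d\geq2$, the group $G_f'$ acts as $SL_d$, $Sp_d$, $SO_d$, $G_2$ (for $d=7$), or $Spin_7$ (for $d=8$).
\end{theorem}

Call $f$ {\it symmetric} if $f(b-x)=c-f(x)$ for some $b,c\in\C$. Call $f$ {\it special} if it is obtained from $x^n$, or from the Chebyshev polynomial $T_n$, by composing on both sides with polynomials of degree one.

\begin{theorem}\label{t2} Let $f$ be indecomposable and not special. Then $G_f'=Sp_{n-1}$ if $f$ is symmetric, and $G_f'=SL_{n-1}$ otherwise.
\end{theorem}

\begin{theorem}\label{t3} Let $f\in\Z[x]$ be indecomposable and not special. Set $\mathcal K=USp(n-1)$ if $f$ is symmetric, and $\mathcal K=SU(n-1)$ otherwise. Then for every $k\geq1$
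$$\frac1p\sum_{a\in\F_p^*}|S(a;p)|^{2k}=\int_{\mathcal K}|\tr g|^{2k}dg+O_{f,k}(p^{-1/2}).$$
Thus, as $p\to\infty$, the numbers $|S(a;p)|$ become distributed like $|\tr g|$ for a Haar-random $g\in\mathcal K$. In particular, their fourth moment tends to $3$ if $f$ is symmetric, and to $2$ otherwise.
\end{theorem}

The group $G_2$ does occur. For $f=x^{14}+x^2$, a change of variables turns one summand into the equation $y^{(7)}=ty'+y/2$, whose group is $G_2$ (\cite{esde}, Theorem 2.10.5). We do not know whether $Spin_7$ occurs. For decomposable $f$, we do not decide which group of the list corresponds to a given summand, or how different summands are correlated.

Our proof has some features in common with Pakovich's solution of the parametric center problem for the Abel equation \cite{pak}. There, one condition yields two moment problems. Each has many solutions, described with the help of \cite{pm}, and the two descriptions are confronted by means of a few initial coefficients and of arithmetic restrictions coming from roots of unity. Here we compare two nilpotent elements $X$, $\overline X$ of the Lie algebra of $G_f$. The first is read off from the two initial terms of $f$, and the second is its complex conjugate. Their compatibility leaves a short list of cases. The unwanted ones are removed by \cite{pm} and by the action of the Galois group of $\Q(e^{2\pi i/n})$.

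In Section 2 we describe the differential system and its summands. In Section 3 we show that $X$ lies in the Lie algebra of $G_f$. This is the only step which needs Hodge theory; it is modelled on the fact that a monodromy group is normalized by the Mumford--Tate group (see \cite{an}). Theorem \ref{t1} is proved in Section 4, and Theorems \ref{t2} and \ref{t3} in Section 5.

\section{Exponential integrals and the polynomial moment problem}
\subsection{The differential system}

Take $z=f^{1/n}$ as a coordinate near infinity, and set $\zeta=e^{2\pi i/n}$. For $s\in\Z/n$ and large $h>0$, let $x_s(h)$ be the root of $f(x)=h$ with $z=\zeta^sh^{1/n}$. For $\lambda>0$, a contour is determined by the numbers $v_s$ of times it leaves to infinity along the curves $x_s(h)$. Thus
$$V=\Big\{v\in\C^{\Z/n}:\ \sum_s v_s=0\Big\}.$$
Set $\widehat v_k=\sum_sv_s\zeta^{sk}$.

\begin{lemma}\label{mom} Let $Q=\sum_kq_kz^k$ be the expansion of a polynomial $Q$ at infinity. Then
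$$\sum_sv_sQ(x_s(h))=\sum_{n\nmid k}\widehat v_kq_kh^{k/n},\ \ \ \ \int_ve^{-\lambda f}dQ=\sum_{n\nmid k}\widehat v_kq_k\,\Gamma\Big(1+\frac kn\Big)\lambda^{-k/n}.$$
In particular, the integral and the algebraic function $\sum_s v_sQ(x_s(h))$ determine each other.
\end{lemma}
\pr The first equality is clear. The terms of $Q$ with $n\mid k$ add up to $\frac1n\sum_sQ(x_s)$. This is a polynomial in $f$, so it does not contribute to the integral. For the other terms, move the contour to the region where the expansion converges and apply Hankel's formula. \qed

For $1\leq j\leq n-1$, let $F_j=z^j+\sum_{k\geq1}b_{jk}z^{-k}$ be the polynomial part of $z^j$ (the Faber polynomial), and set $\theta_j=dF_j/j$. Expanding in $z$, we obtain
\be\label{U} f\theta_j-\frac1nF_j\,df=\sum_{l=1}^{n-1}U_{jl}\theta_l,\ \ \ \ U_{jl}=-\frac{j+n-l}{j}\,b_{j,n-l}.\ee
So $U$ is the matrix of multiplication by $f$ modulo $f'$, and its eigenvalues are the critical values of $f$. Since $F_j\,dF_k$ has no residue, $kb_{jk}=jb_{kj}$. Therefore
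\be\label{sym} U_{jl}=U_{n-l,n-j}.\ee

Integration by parts gives
\be\label{parts} \lambda^{-1}\int_ve^{-\lambda f}dQ=\int_ve^{-\lambda f}Q\,df.\ee
Hence the integrals \eqref{int} are exactly the combinations of the $Y_j=\int_ve^{-\lambda f}\theta_j$ with coefficients in $\C[\lambda^{-1}]$. By \eqref{U} and \eqref{parts}, the vector $Y=(Y_j)$ satisfies
\be\label{sys} \lambda Y'=-(\mu+\lambda U)Y,\ \ \ \ \mu={\rm diag}\Big(\frac1n,\frac2n,\dots,\frac{n-1}n\Big).\ee
The eigenvalues of $\mu$ differ by less than one. So \eqref{sys} has a fundamental matrix $P(\lambda)\lambda^{-\mu}$, where $P=1+P_1\lambda+\dots$ and $P^{-1}$ are entire of exponential type, and
\be\label{P1} (P_1)_{jl}=-\frac{n\,U_{jl}}{n+j-l}.\ee
By Lemma \ref{mom}, the contour $v$ gives the solution $P(\lambda)\lambda^{-\mu}y$ with
\be\label{y} y_j=\frac1n\,\Gamma\Big(\frac jn\Big)\widehat v_j.\ee
We write elements of $G_f$ as matrices in the coordinates $y_j$. The monodromy of \eqref{sys} is $\sigma=e^{-2\pi i\mu}$.

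\subsection{Blocks}

The monodromy group of the covering $f$ acts on $V$ and contains the cycle $s\mapsto s+1$, whose eigenvalues are distinct. Hence $V$ is a direct sum of pairwise non-isomorphic irreducible modules
$$V_J=\{v:\ \widehat v_k=0\ \text{ for }k\notin J\},$$
where the sets $J$ form a partition of $\{1,\dots,n-1\}$. We call these sets {\it blocks}, and regard their elements also as residues modulo $n$.

An automorphism of $\C$ with $\zeta\mapsto\zeta^u$, applied to the coordinates $v_s$, takes the $j$th coordinate axis of \eqref{y} to the $uj$th one. So it takes $V_J$ to $V_{uJ}$. We call the blocks $J$ and $uJ$ {\it conjugate}.

\begin{lemma}\label{irr} The matrix $U$ is block diagonal, and each $V_J$ is an irreducible $G_f$-module.
\end{lemma}
\pr The projector onto an irreducible summand commutes with the monodromy of $f$. Therefore it takes the vector $(Q(x_s(h)))_s$ to a vector of the same form, defined by another polynomial. In other words, the terms of $Q=\sum q_kz^k$ with $k\in J$ modulo $n$ add up to a polynomial. For $Q=F_j$, $j\in J$, this polynomial is $z^j+O(1/z)$, so it equals $F_j$. By \eqref{U}, it follows that $U_{jl}=0$ for $l\notin J$.

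Let $v\in V_J$ be non-zero, and suppose that $\sum_{j\in J}q_j(\lambda)Y_j=0$ with $q_j\in\C[\lambda^{-1}]$. The left side has the form $\int_ve^{-\lambda f}dQ$, with $Q$ independent of $v$. By Lemma \ref{mom}, $\sum v_sQ(x_s(h))=0$. By analytic continuation, this holds for all $v\in V_J$. Hence so does the original relation, and all $q_j$ vanish. Thus the coordinates of every non-zero solution are independent over $\C(\lambda)$, which means irreducibility. \qed

The solution of the polynomial moment problem is based on the following description of the subspaces of $V$ irreducible over $\Q$, which we state in our notation.

\begin{theorem}[\cite{pm}, Theorem 3.1]\label{pm} Let $\mathcal D$ be the set of degrees of the polynomials $B$ with $f=\widetilde f\circ B$. For $d\in\mathcal D$, $d<n$, let $\Lambda_d$ be the set of those $j$, $1\leq j\leq n-1$, which are divisible by $d$ but by no proper multiple of $d$ lying in $\mathcal D$. Then the sets $\Lambda_d$ are exactly the unions of classes of conjugate blocks.
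\end{theorem}

\subsection{Lemmas related to the Galois group}

\begin{lemma}\label{ram}
a) In the coordinates $v_s$, the group $G_f$ is defined over $\Q$.

\noindent b) The group of components of $G_f$ is generated by $\sigma$.

\noindent c) If $\sigma$ acts trivially on a $G_f$-module, then the image of $G_f$ in this module is a torus.
\end{lemma}
\pr The only singularity of \eqref{sys} besides infinity is the regular singularity at zero. So, by Ramis's density theorem (see \cite{ps}, Chapter 8), $G_f$ is the Zariski closure of the group generated by the exponential torus, the formal monodromy and the Stokes matrices at infinity.

For a generic $\arg\lambda$, the steepest descent contours from the critical points give a decomposition $V=\oplus V_t$ over the critical values $t$, defined over $\Q$. The integrals over $V_t$ are Laplace transforms of algebraic functions along a ray from $t$. Hence they are the Borel sums of the formal solutions with the factor $e^{-\lambda t}$. The exponential torus acts by scalars on the $V_t$, and is cut out by the integer relations between the $t$. The other generators describe how the contours change when $\arg\lambda$ rotates, so they are rational. This proves a).

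Part b) holds because a finite covering of $\C^*$ is cyclic. To prove c), recall that $\sigma$ is a product of the formal monodromy, which is block diagonal, and of two unipotent block triangular matrices of opposite shapes, which determine all Stokes matrices. If $\sigma$ is trivial on a module, all three factors are trivial on it, and only the torus remains. \qed

Denote by $\h_J$ the Lie algebra of the image of $G_f'$ in $GL(V_J)$. By Lemma \ref{ram}, a), an automorphism of $\C$ with $\zeta\mapsto\zeta^u$ takes $\h_J$ to $\h_{uJ}$.

\begin{lemma}\label{red} It is enough to prove Theorem \ref{t1} for blocks containing $1$, and for
\be\label{norm} f=x^n+ax^\kappa+\text{lower terms},\ \ \ a\neq0,\ \ \ 1\leq\kappa\leq n-2.\ee
\end{lemma}
\pr By Theorem \ref{pm}, after conjugating $J$ we may assume that $d\in J\subset d\Z$, where $f=\widetilde f\circ B$ and $\deg B=d$. The Faber polynomials of $f$ and $\widetilde f$ are related by $F_{dj}=\widetilde F_j\circ B$. So the system of the block $J$ of $f$ is the system of the block $J/d$ of $\widetilde f$. An affine change of $x$ does not affect the group. It brings $f$ either to the form \eqref{norm} or to $x^n+c$, and in the last case all blocks have one element. \qed

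\section{Initial coefficients and the Galois group}

In Sections 3 and 4 we assume \eqref{norm}, and set $N=n-\kappa\geq2$. For $j<N$ we have $F_j=x^j$, and the left side of \eqref{U} is
$$x^{j-1}\Big(f-\frac{xf'}n\Big)dx=\Big(\frac{aN}n\,x^{j+\kappa-1}+\dots\Big)dx.$$
Hence the highest non-zero diagonal of $U$ is a multiple of
$$X=\sum_{j=1}^{N-1}E_{j,j+\kappa},$$
where the $E_{jl}$ are the matrix units. By \eqref{P1}, the same is true for $P_1$. Being a diagonal of $U$, the matrix $X$ preserves blocks. We use the same letters $\mu$, $U$, $X$ for restrictions to a block.

\begin{proposition}\label{main} Let $J$ be a block, and $\A=\End(V_J)$. Then every $G_f$-invariant subspace of $\A$ is invariant under $\ad\mu$ and $\ad X$.
\end{proposition}

Throughout this section, $D=\ad\mu$ and $C=\ad U$. Thus $DE_{ij}=\frac{i-j}nE_{ij}$.

\subsection{The curves $f(x)-f(y)=h$}

Set $H=f(x)-f(y)$, and let $R_h$ be the projective closure of the curve $H=h$. It is reduced, and it is smooth for $h$ outside the set $\Sigma$ of eigenvalues of $C$. Set
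$$\eta_{ij}=\theta_i(x)\wedge\theta_{n-j}(y),\ \ \ \ \omega_{ij}=\eta_{ij}/dH,\ \ \ \ 1\leq i,j\leq n-1.$$
The $\eta_{ij}$ with $i<j$ span the forms $g\,dx\wedge dy$ with $\deg g\leq n-3$. So the corresponding $\omega_{ij}$ form a basis of $H^{1,0}(R_h)$. We call pairs $(i,j)$ with $i<j$ {\it upper}.

By \eqref{U} and \eqref{sym},
$$H\eta_{ij}=(U\eta-\eta U)_{ij}+dH\wedge\xi_{ij},\ \ \ \ \xi_{ij}=\frac1n\big(F_i(x)\theta_{n-j}(y)-F_{n-j}(y)\theta_i(x)\big),$$
and $d\xi_{ij}=(1+\frac{i-j}n)\eta_{ij}$. Therefore the matrix $I=(\oint\omega_{ij})$ of periods over any cycle of the affine curve satisfies
\be\label{pf} (h-C)I'=DI.\ee
(Picard--Fuchs systems of this form are studied in \cite{ny}.)

Rescale $x$ and $y$ by $h^{1/n}$ and let $h\to\infty$. Then $R_h$ tends to the smooth Fermat curve $x^n-y^n=1$, and $h^{(j-i)/n}\omega_{ij}$ tends to
$$\omega_{ij}^\infty=x^{i-1}y^{n-j-1}dx\wedge dy/d(x^n-y^n).$$
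As is well known, these forms are a basis of the cohomology of the affine Fermat curve. They are eigenvectors, with distinct characters, of the group which multiplies $x$ and $y$ by $n$th roots of unity. Those with $i<j$ span $H^{1,0}$, and those with $i>j$ span $H^{0,1}$. In particular, every solution of \eqref{pf} is a period matrix.

The groups $H^1(R_h)$ form a flat bundle over $\C\setminus\Sigma$. It carries the flat Hermitian form $i\int\alpha\wedge\overline\beta$, which is positive on $H^{1,0}$ and negative on $H^{0,1}$.

\begin{lemma}\label{const} Let $\psi$ be a flat endomorphism of $H^1(R_h)$ preserving $H^{1,0}$ and $H^{0,1}$. Then for every upper pair $a$ we have $\psi\omega_a=\sum_bm_{ab}\omega_b$, where $b$ runs over upper pairs and the $m_{ab}$ are constants.
\end{lemma}
\pr The $m_{ab}$ are holomorphic on $\C\setminus\Sigma$. The adjoint $\psi^\dagger$ is flat, so $\tr\psi^\dagger\psi$ is constant. Hence $\|\psi\omega_a\|\leq M\|\omega_a\|$ in the Hodge norm, with $M$ independent of $h$.

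Let $\Delta$ be a disc in the $h$-plane, and set $\eta=\sum m_{ab}(H)\eta_b$. By Fubini's theorem,
$$\int_{H^{-1}(\Delta)}|\eta|^2\leq M^2\int_{H^{-1}(\Delta)}|\eta_a|^2.$$
The right side is finite, since near the points at infinity of $R_h$ the form $\eta_a$ is holomorphic in the coordinates $(1/x,h)$. A square integrable holomorphic form extends across a divisor, so $\eta$ is holomorphic on $\C^2$.

No non-zero polynomial of degree at most $n-3$ vanishes on a fibre $H=t$. So we can choose smooth points of this fibre at which the values of the $\eta_b$ form an invertible matrix. Evaluating $\eta$ along local sections of $H$ through these points, we see that the $m_{ab}$ are holomorphic at $t$. Thus they are entire.

Finally, the matrix of $\psi$ in the basis $h^{(j-i)/n}\omega_{ij}$ is bounded as $h\to\infty$. Since $0<(j-i)/n<1$, this gives $m_{ab}=o(|h|)$. \qed

By Lemma \ref{irr}, the $\omega_{ij}$ with $i,j\in J$, $i\neq j$, span a flat summand $\mathbb V_J$ of $H^1(R_h)$. The remaining $\omega_{ij}$ with $i\neq j$ span a flat complement. The two are orthogonal, as one sees on the Fermat curve.

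\begin{lemma}\label{flat} The bundle $\mathbb V_J$ has no non-zero flat subbundle contained in $H^{1,0}$.
\end{lemma}
\pr Let $\mathbb L$ be such a subbundle. Apply Lemma \ref{const} to the orthogonal projector onto $\mathbb L$. We find that $\mathbb L=\{\ell(\omega):\ell\in L\}$, where $L$ is a fixed space of linear functionals on $\A$ involving only upper entries.

Since $\mathbb L$ is flat, \eqref{pf} gives $L(h-C)^{-1}D\subset L$. Expanding in $1/h$, we get $LC^kD\subset L$ for all $k\geq0$. In particular, $LD=L$. The space $\widetilde L=\sum_{k\geq 0}LC^k$ is therefore invariant under $C$, and $\widetilde LD=L$. So $\widetilde L$ is invariant under $D$, and the trace of $D$ on it equals the trace on $L$, which is negative.

On the other hand, by Lemma \ref{irr} the Lie algebra $\mathfrak l$ generated by $\mu$ and $U$ is irreducible on $V_J$. So $\mu$ lies in $[\mathfrak l,\mathfrak l]$ up to a scalar, and $D$ has zero trace on every $\mathfrak l$-invariant subspace of $\A^*$. This is a contradiction. \qed

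\subsection{Proof of Proposition \ref{main}}

The module $\A$ is semisimple. So it is enough to show that every $\phi\in\End_{G_f}(\A)$ commutes with $D$ and $\ad X$.

The module $\A$ is the space of solutions of
\be\label{end} \lambda Z'=-(D+\lambda C)Z,\ee
the solution corresponding to $Z_0$ being $Z=P\lambda^{-\mu}Z_0\lambda^\mu P^{-1}$. Since $\phi$ commutes with $G_f$, it acts on solutions as $Z\mapsto\Phi(\lambda)Z$, where $\Phi$ is rational. It has no poles on $\C^*$, so it is a Laurent polynomial.

\vskip 0.2cm
\noindent{\it Step 1. The action on cycles.} Denote by $\widehat Z$ the series obtained from the expansion of $Z$ at zero by the substitution $\lambda^{-s}\mapsto h^s/\Gamma(s+1)$. It converges for large $h$, because $P^{\pm1}$ have exponential type. The substitution takes $\lambda$ to $\partial_h$ and $\lambda\partial_\lambda$ to $-h\partial_h$, so $\widehat Z$ satisfies \eqref{pf}. Moreover,
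$$h^{(j-i)/n}\widehat Z_{ij}\to(Z_0)_{ij}/\Gamma\Big(1+\frac{i-j}n\Big),\ \ \ h\to\infty.$$
Thus the matrices $Z_0$ of size $n-1$ are identified with cycles on the affine curve. Up to non-zero constants, the entries of $Z_0$ are the periods of the $\omega_{ij}^\infty$. The small loops around the points at infinity correspond to diagonal matrices.

It follows from \eqref{end} that, for $k\geq1$,
$$\widehat{\lambda^kZ}=\partial_h^k\widehat Z,\ \ \ \ \widehat{\lambda^{-k}Z}=(k+D)^{-1}(h-C)\,\widehat{\lambda^{1-k}Z}.$$
Together with \eqref{pf}, this shows that $\widehat{\Phi Z}=\Psi(h)\widehat Z$ for a rational matrix $\Psi$. Extend $\phi$ by zero to the matrix units outside $J\times J$. Then $\phi$ commutes with the monodromy of the curves. It also commutes with $e^{2\pi iD}$, and so preserves diagonal matrices. Hence it induces a flat endomorphism $\psi$ of $H^1(R_h)$, supported on $\mathbb V_J$.

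\vskip 0.2cm
\noindent{\it Step 2. The map $\phi$ commutes with $D$.} The eigenvalues of $D$ lie in $(-1,1)$. Therefore $\phi=\phi_{-1}+\phi_0+\phi_1$, where $[D,\phi_k]=k\phi_k$, and $\phi_{\pm1}$ involve only off-diagonal entries. On the Fermat curve, this is the decomposition of $\psi$ into components of Hodge types $(0,0)$ and $(\pm1,\mp1)$.

By the theorem of the fixed part (\cite{hodge}, \S 4.1; \cite{sch}, Theorem 7.22), the Hodge components of a flat endomorphism of a polarized variation of Hodge structure on an algebraic curve are flat. Suppose that $\phi_1$ or $\phi_{-1}$ is non-zero. Then the corresponding component of $\psi$, or its adjoint, has a non-zero flat image inside $\mathbb V_J\cap H^{1,0}$. This contradicts Lemma \ref{flat}.

Thus $[D,\phi]=0$, and $\psi$ satisfies the assumptions of Lemma \ref{const}. Besides,
\be\label{Phi} \Phi={\rm Ad}P\circ\phi\circ{\rm Ad}P^{-1}=\phi+\lambda[\ad P_1,\phi]+\dots\ee

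\vskip 0.2cm
\noindent{\it Step 3. The upper rows of $\Phi$ are constant.} Fix an upper pair $a$ in $J\times J$. For a solution $Z$ of \eqref{end}, set
$$r(Z)=(\Phi Z)_a-\sum_bm_{ab}Z_b.$$
By Lemma \ref{const}, $\widehat{r(Z)}=0$. So the expansion of $r(Z)$ contains only integer powers of $\lambda$, and $r(Z)$ is single-valued. The map $r$ commutes with $G_f$. By Lemma \ref{ram}, c), the group $G_f$ acts on its image through a torus.

If $r\neq0$, then by semisimplicity $r$ is non-zero on some invariant line of $\A$, on which $G_f$ acts by a character of this torus. A matrix spanning an invariant line is invertible, since its kernel is invariant. Taking determinants, we see that the character has finite order, and hence is trivial. By Schur's lemma, the line consists of scalar matrices. But $\phi$ preserves the scalar matrices, and their upper entries vanish. Hence $r=0$.

\vskip 0.2cm
\noindent{\it Step 4. The map $\phi$ commutes with $\ad X$.} By Step 3 and \eqref{Phi}, the upper entries of $[\ad P_1,\phi]Z$ vanish for all $Z\in\A$. Since $\phi$ preserves each diagonal, we may take the highest diagonal of $P_1$ in this statement. So, for $T=[\ad X,\phi]$, the upper entries of $TZ$ vanish for all $Z$.

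If $Z$ is upper triangular, then $TZ$ is strictly upper triangular, and so $TZ=0$. The transpose $\phi^t$ of $\phi$ with respect to the form $\tr Z_1Z_2$ also commutes with $G_f$, and $T^t=[\ad X,\phi^t]$. So the upper entries of $T^tZ_1$ vanish as well. For strictly lower triangular $Z$ this gives $\tr (TZ)Z_1=\tr Z(T^tZ_1)=0$ for all $Z_1$. Thus $T=0$. \qed

\begin{corollary}\label{cor} For every block $J$, the algebra $\h_J$ is irreducible on $V_J$. It contains the traceless part of $\mu$, the matrix $X$, and the matrix
\be\label{rho} \overline X=\sum_{j<N}\rho_jE_{j+\kappa,j},\ \ \ \ \rho_j=\frac{\Gamma(\frac{j+\kappa}n)}{\Gamma(\frac jn)}\cdot\frac{\Gamma(\frac{N-j+\kappa}n)}{\Gamma(\frac{N-j}n)},\ee
all restricted to $J$.
\end{corollary}
\pr Suppose that the identity component of $G_f$ is reducible on $V_J$. By Lemma \ref{ram}, b), its commutant then contains an eigenvector $Z$ of $\sigma$ with an eigenvalue different from one. The line $\C Z$ is invariant, so $Z$ is invertible. By Proposition \ref{main}, $Z$ is an eigenvector of $\ad\mu$ with a non-zero eigenvalue, so $Z$ is nilpotent. This contradiction shows that $\h_J$ is irreducible.

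By Proposition \ref{main}, $\mu$ and $X$ normalize $\h_J$. The normalizer of an irreducible semisimple algebra consists of its elements and the scalars, which gives the claim for $\mu$ and $X$.

By \eqref{y}, the complex conjugation of contours acts by
$$y_j\mapsto\tau_j\overline{y_{n-j}},\ \ \ \ \tau_j=\Gamma(j/n)/\Gamma(1-j/n).$$
It takes $\h_{-J}$ to $\h_J$, and it takes $X$ to $\sum(\tau_{j+\kappa}/\tau_j)E_{j+\kappa,j}=\overline X$. \qed

\section{Proof of Theorem \ref{t1}}
\subsection{Plan of the proof}

Let $J$ be a block, and $\h=\h_J$. The eigenvalues of $\mu$ are distinct. So, by Corollary \ref{cor}, the diagonal matrices in $\h$ form a Cartan subalgebra, and the coordinate axes have pairwise distinct weights $\chi_j$, $j\in J$. We first compare $X$ with $\overline X$, and then record an arithmetic restriction on $J$. After that we treat separately the cases where $\h$ is simple and not simple.

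If $j\in J$ and $j<N$, then $\alpha=\chi_j-\chi_{j+\kappa}$ is a root of $\h$. We say that such a root {\it occurs in} $X$. An $\alpha$-{\it string of length} $s\geq1$ is a maximal sequence $j,j+\kappa,\dots,j+s\kappa$ in $J$ in which the weights of consecutive terms differ by $\alpha$. These strings correspond to the non-trivial irreducible summands of $V_J$ under the subalgebra $\mathfrak{sl}_2$ of the root $\alpha$.

\begin{lemma}\label{str} Let $\alpha$ be a root occurring in $X$.

\noindent 1) There is at most one $\alpha$-string of each length $s\geq2$. If it starts at $j$, then $\rho_j:\rho_{j+\kappa}=s:2(s-1)$.

\noindent 2) There are at most two $\alpha$-strings of length one. If there are two, they start at $j$ and $N-j$ for some $j$.

\noindent 3) If there is a string of length at least two, or there are two strings of length one, then $J=-J$.
\end{lemma}
\pr The component of $X$ of weight $\alpha$ and the component of $\overline X$ of weight $-\alpha$ are opposite root vectors. Their commutator is a multiple of the coroot. By the formulas for the representations of $\mathfrak{sl}_2$, on a string of length $s$ starting at $j$ we have
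\be\label{sl2} \rho_{j+(i-1)\kappa}=c\,i(s+1-i),\ \ \ 1\leq i\leq s,\ee
with the same constant $c$ for all $\alpha$-strings.

For $\varepsilon>0$, the function $\log\Gamma(x+\varepsilon)-\log\Gamma(x)$ is strictly concave, because $(\log\Gamma)''$ decreases. So $\log\rho_j$ is a strictly concave function of $j$, symmetric under $j\mapsto N-j$. Hence $\rho_j=\rho_l$ only if $l=j$ or $l=N-j$.

This proves 2). For $s\geq2$, comparing $i=1$ and $i=s$ in \eqref{sl2} gives $2j+s\kappa=n$, which proves 1). In either case of 3), the block $J$ meets the block $-J$, since $n-(j+\kappa)=N-j$. \qed

Let $K$ be the stabilizer of $J$ in $(\Z/n)^*$. Conjugate blocks have the same stabilizer. By Lemma \ref{ram}, a), multiplication by $u\in(\Z/n)^*$ takes the pairs $(j,l)$ for which $\chi_j-\chi_l$ is a root of a simple ideal of $\h_J$ to the analogous pairs for a simple ideal of $\h_{uJ}$.

\begin{lemma}\label{K} Let $j\in J$ and $g=\gcd(j,n)$. Then the elements $l\in J$ with $\gcd(l,n)=g$ form one $K$-orbit, and $K$ contains the group $K_g$ of units congruent to $1$ modulo $n/g$. In particular, if $1\in J$, $K\subset\{\pm1\}$ and $n>6$, then $J\subset\{\pm1,\pm l\}$ for some even $l$.
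\end{lemma}
\pr If $uJ$ meets $J$, then $u\in K$. This gives the first statement. Suppose that $K\subset\{\pm1\}$. If $-1\in K_g$, then $n/g=2$ and $K_g=(\Z/n)^*$, so $n\leq6$. Otherwise $K_g$ is trivial. Its order is $\varphi(n)/\varphi(n/g)$, so $g\leq2$. \qed

From now on we assume that $1\in J$, as Lemma \ref{red} allows. Then at least one root occurs in $X$.

\subsection{Proof of Theorem \ref{t1} in the case where $\h$ is simple}

By Howe's classification (\cite{howe}, Theorem 4.6.3), the non-trivial irreducible representations of simple Lie algebras with one-dimensional weight spaces are the following, up to automorphisms:
\begin{itemize}
\item the exterior and symmetric powers of the standard representation of $\mathfrak{sl}_r$;
\item the standard representations of $\mathfrak{so}_r$ and $\mathfrak{sp}_r$, and the spin and half-spin representations;
\item the representations of $G_2$, $C_3$, $E_6$, $E_7$ of dimensions $7$, $14$, $27$, $56$ with fundamental highest weights.
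\end{itemize}
We take into account the isomorphisms in low rank and triality, and go through those which are absent from Theorem \ref{t1}.

Consider first $\Lambda^k\C^r$ with $r\geq5$ and $2\leq k\leq r-2$, the spin representations of $B_r$ with $r\geq4$, the half-spin representations of $D_r$ with $r\geq5$, and $E_6$, $E_7$. Here every root has at least
$$\binom{r-2}{k-1},\ \ \ 2^{r-2},\ \ \ 2^{r-3},\ \ \ 6,\ \ \ 12$$
strings of length one, respectively. All these numbers exceed two. For $C_3$, a long root has five strings of length one, and a short root has two strings of length two. So all these cases contradict Lemma \ref{str}.

It remains to consider $S^k\C^r$, $k\geq2$. Every root has a string of length $k$, so $J=-J$. Thus the spectrum of $\mu-\frac12\in\h$ is symmetric about zero. Let $m_1<\dots<m_r$ be the eigenvalues of this element on $\C^r$. Comparing the two smallest and the two largest eigenvalues on $S^k\C^r$, we obtain $m_1+m_r=0=m_2+m_{r-1}$. If $r\geq3$, this produces a multiple eigenvalue of $\mu$, which is impossible. If $r=k=2$, then $\h=\mathfrak{so}_3$.

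Finally, let $r=2$ and $k\geq3$. Then
$$J=\{1,1+\kappa,\dots,1+k\kappa\},\ \ \ 1+k\kappa=n-1.$$
The group $K$ preserves the relation of being neighbours in this sequence. So it preserves the pair of ends, and $K=\{\pm1\}$. If $n>6$, Lemma \ref{K} shows that $k=3$ and $1+2\kappa$ is even, which is absurd. If $n=5$, then $K=J$ has four elements. So $n=6$, $k=4$, $\kappa=1$. In this case the duplication formula for the Gamma function gives
$$\rho_1/\rho_2=\tau_2^2/(\tau_1\tau_3)=2^{-1/3},$$
while Lemma \ref{str}, 1) requires $\rho_1/\rho_2=2/3$.

\subsection{Proof of Theorem \ref{t1} in the case where $\h$ is not simple}

Let $\alpha$ be a root occurring in $X$. Write $V_J=V_1\otimes V_2$, where the simple ideal $\h_1$ having the root $\alpha$ acts on $V_1$, and the other ideals act on $V_2$. Each $\alpha$-string of $V_1$ is repeated $\dim V_2$ times. By Lemma \ref{str}, $\dim V_2=2$, the space $V_1$ has a single $\alpha$-string, this string has length one, and $J=-J$. Thus $\h=\h_1\oplus\mathfrak{sl}_2$. If $\dim V_1=2$, then $\h=\mathfrak{so}_4$.

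Assume that $\dim V_1\geq3$, so that $|J|\geq6$ and $n>6$. Then $\h_1$ is not isomorphic to $\mathfrak{sl}_2$. The root of the ideal $\mathfrak{sl}_2$ splits $J$ into at least three {\it pairs}, all with the same difference. The same is true for each conjugate block, and $K$ permutes its pairs.

By Theorem \ref{pm}, the conjugates of $J$ cover $\Lambda_1$. Let $j\in\Lambda_1$, $j<N$, and apply Lemma \ref{str} to the block containing $j$. The root $\chi_j-\chi_{j+\kappa}$ is not a root of the ideal $\mathfrak{sl}_2$, since the latter has at least three strings. So it is a root of the other ideal. It has exactly two strings, which start at the two elements of a pair. Therefore
\be\label{pair} j\neq N-j,\ \text{ and }\ \{j,N-j\}\ \text{ is a pair}.\ee

Let us find which $j<N$ lie in $\Lambda_1$ by comparing initial coefficients (cf. \cite{pak}, Lemma 3.1). Suppose that $f=\widetilde f\circ B$, where $B$ is monic, $B(0)=0$, and $1<d=\deg B<N$. The first $d$ coefficients of $f$ and $B^{n/d}$ coincide, so \eqref{norm} gives $B=x^d$. Then $U_{jl}=0$ unless $j\equiv l$ modulo $d$, and by irreducibility $J\subset1+d\Z$. Since $J=-J$, we get $d=2$. Thus $\Lambda_1$ contains all $j<N$ if $f$ is not even, and all odd $j<N$ if $f$ is even.

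Suppose that $f$ is not even. By \eqref{pair}, $N$ is odd, and $j=(N-1)/2$ gives a block whose pairs have difference one. Hence $K\subset\{\pm1\}$. By Lemma \ref{K}, $|J|\leq4$, a contradiction.

Suppose that $f$ is even. Then $n$ and $N$ are even, and $J$ consists of odd numbers. By \eqref{pair}, $N/2$ is even, and $j=N/2-1$ gives a block whose pairs have difference two. Hence all elements of $K$ are congruent to $\pm1$ modulo $n/2$, and $|K|\leq4$.

Since $|J|\geq6$, Lemma \ref{K} shows that $J$ has an element with $g=\gcd(j,n)>1$. The number $g$ is odd. So $K_g$ has order at least $\varphi(g)\geq2$, and it injects into $(\Z/\frac n2)^*$. It follows that $g=3$, and that some unit is congruent to $1$ modulo $n/3$ and to $-1$ modulo $n/2$. This forces $n=12$ and $J=\{1,3,5,7,9,11\}$. But then $5\in K$ takes the pair $\{1,3\}$ to $\{5,3\}$, which is not a pair. This contradiction finishes the proof of Theorem \ref{t1}. \qed

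\section{Indecomposable polynomials}

In this section $f$ is indecomposable and not special. Then $n\geq4$. By Fried's theorem \cite{fr}, the polynomial $(f(x)-f(y))/(x-y)$ is irreducible, that is, the monodromy group of $f$ is doubly transitive. So there is only one block.

\subsection{Proof of Theorem \ref{t2}}

All the groups in Theorem \ref{t1} other than $SL_d$ preserve a bilinear form, and only $Sp_d$ preserves an alternating one. An invariant form is unique up to a factor. Therefore Theorem \ref{t2} follows from the next two lemmas.

\begin{lemma} If $f$ is symmetric, then $G_f'$ preserves a non-degenerate alternating form.
\end{lemma}
\pr Adding a constant to $f$ multiplies the solutions by $e^{c\lambda}$ and does not change $G_f'$. So we may assume that $f$ is odd. Then $n$ is odd, $F_j$ has the parity of $j$, and $U_{jl}=0$ unless $l-j$ is odd. By \eqref{sym} and \eqref{sys}, the expression $\lambda\sum_j(-1)^jY_j\widetilde Y_{n-j}$ is constant for any two solutions $Y$, $\widetilde Y$. This is the required form. \qed

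\begin{lemma} If $G_f'$ preserves a non-zero bilinear form, then $f$ is symmetric.
\end{lemma}
\pr The group $G_f$ multiplies the form by a character. This character corresponds to a system of order one which is regular at zero, has no singularities on $\C^*$, and has slope at most one at infinity. So its solution is $\lambda^\alpha e^{-c\lambda}$. By \eqref{sym}, the system dual to \eqref{sys} is isomorphic to the system of $-f$. Hence the system of $f$ is isomorphic to the system of $c-f$ multiplied by $\lambda^\alpha$. For both $f$ and $c-f$, the eigenvalues of $\sigma$ are all the $n$th roots of unity except $1$. So $\alpha\in\Z$.

It follows that some non-zero integral \eqref{int} of $f$ is also an integral \eqref{int} of $c-f$. By Lemma \ref{mom}, the corresponding algebraic functions coincide. So the permutation representations of the coverings $f$ and $c-f$ have a common non-trivial summand. Both are doubly transitive, and counting orbits on pairs shows that $f(x)+f(y)-c$ has exactly two irreducible factors.

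The rest is a form of the classical fact that a non-trivial cyclic difference set has no multiplier $-1$ (see \cite{jo}). The highest homogeneous part of one factor is proportional to $\prod_{\xi\in\Delta}(y-\xi x)$, where $\Delta$ is a set of $k$ roots of $\xi^n=-1$, and $0<k<n$. By double transitivity, the number $e=|\Delta\cap\nu\Delta|$ is the same for all $n$th roots of unity $\nu\neq1$. Thus
\be\label{ds} k(k-1)=e(n-1).\ee
This excludes $k=n/2$. So the exchange of $x$ and $y$ preserves each factor, and $\Delta^{-1}=\Delta$.

The involution $(\xi,\xi')\mapsto(1/\xi',1/\xi)$ acts on the $e$ representations $\nu=\xi/\xi'$ with $\xi,\xi'\in\Delta$. Counting its fixed points, we obtain
$$\#\{\xi\in\Delta:\ \xi^2=\nu\}\equiv e\pmod 2,\ \ \ \nu\neq1.$$
Let $n$ be even. For $\nu=\zeta^2$ the left side is zero, so $e$ is even. Then the congruence shows that $\Delta=-\Delta$. So $e=k$, and \eqref{ds} gives $k=n$, which is impossible.

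Hence $n$ is odd. Now each $\nu\neq 1$ has exactly one square root with $\xi^n=-1$, and so $\Delta$ or its complement is $\{-1\}$. The corresponding factor is $x+y-b$, and $f(b-x)=c-f(x)$. \qed

\subsection{Proof of Theorem \ref{t3}}

Set $\varepsilon=1$ if $f$ is symmetric, and $\varepsilon=0$ otherwise. We return to the curves $R_h$ of Section 3.1.

\begin{lemma}\label{comm} The commutant of the monodromy group of $H^1(R_h)$ has dimension at most $1+\varepsilon$.
\end{lemma}
\pr By Theorem \ref{t2}, system \eqref{end} is the sum of the trivial system and of $1+\varepsilon$ pairwise non-isomorphic irreducible non-trivial ones.

Let $\mathcal M$ be the holonomic module over the Weyl algebra defined by \eqref{pf}. Under the Fourier transform $\partial_h=\lambda$, $h=-\partial_\lambda$, its relations become the equations for $Z/\lambda$, where $Z$ satisfies \eqref{end}. So the simple subquotients of $\mathcal M$ are of three kinds. Those supported at $\lambda=0$ are constant connections in $h$. The one corresponding to the trivial summand of \eqref{end} is supported at $h=0$. Finally, there are $1+\varepsilon$ further ones, pairwise non-isomorphic.

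A simple module is determined by its restriction to an open set where it is non-zero, and this restriction is simple. System \eqref{pf}, being a Picard--Fuchs system, has regular singularities. Hence its monodromy representation has at most $1+\varepsilon$ non-trivial composition factors, pairwise non-isomorphic. The representation on $H^1(R_h)$ has no trivial factors, because its monodromy at infinity has no eigenvalue one. \qed

Let $p$ be sufficiently large. In the symmetric case $b$ and $c$ are rational, and shifts do not change $|S(a;p)|$. So we may assume that $f$ is odd.

Let $\mathcal F$ be the $\ell$-adic sheaf on $\mathbb G_m$ over $\F_p$ with trace function $-S(a;p)$. It is lisse of rank $d=n-1$, pure of weight zero, and tame at zero. Wild inertia at infinity acts through the additive characters of $ta$, where $t$ runs over the critical values of $f$ (see \cite{esde}, Chapter 7). Let $G$ be the geometric monodromy group of $\mathcal F$, which is reductive by \cite{weil}. If $f$ is odd, the cup product composed with $x\mapsto-x$ shows that $G\subset Sp_d$.

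\begin{proposition}\label{geom} For large $p$, the group $G$ equals $Sp_d$ if $f$ is odd, and contains $SL_d$ if $f$ is not symmetric.
\end{proposition}
\pr Let $q$ be a power of $p$, and let $\nu(h)$ be the number of solutions of $f(x)-f(y)=h$ over $\F_q$. By Parseval's identity, the normalized sums over $\F_q$ satisfy
\be\label{pars} \frac1q\sum_{a\neq0}|S(a;q)|^4=\frac1{q^2}\sum_{h\in\F_q}(\nu(h)-q)^2.\ee
By \cite{weil}, for a lisse sheaf of weight zero on a curve, the upper limit as $q\to\infty$ of the mean square of the trace function is the dimension of the commutant of the geometric monodromy group. So the upper limit of the left side of \eqref{pars} is $M_4=\dim\End_G(\End\,\mathcal F)$.

Consider the right side. Over $\C$, the curve $R_0$ has two components. The other $R_h$ are irreducible: otherwise the coverings $f$ and $f+h$ would have isomorphic permutation representations, and the set of critical values would be invariant under the shift by $h$. These properties persist modulo large primes. So $h=0$ contributes $1+o(1)$ to \eqref{pars}, and the other singular fibres contribute $o(1)$.

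For smooth fibres, $q-\nu(h)$ is the trace of Frobenius on $H^1(R_h)$, up to $O(1)$. By the tame specialization theorem (\cite{esde}, \S 8.17), for large $p$ the geometric monodromy group of $H^1(R_h)$ is the same as over $\C$. By Lemma \ref{comm}, these fibres contribute at most $1+\varepsilon+o(1)$. Thus $M_4\leq2+\varepsilon$.

It follows that $\End\,\mathcal F$ is the sum of the scalars and of irreducible modules of dimension $d^2-1$ if $\varepsilon=0$, and of dimensions $d(d+1)/2$ and $d(d-1)/2-1$ if $\varepsilon=1$. Larsen's alternative (\cite{lar}, Theorem 1.1.6) states that a reductive group with $M_4=2$ contains $SL_d$, and that a reductive subgroup of $Sp_d$, $d\geq4$, with $M_4=3$ equals $Sp_d$, unless its image in $PGL_d$ is finite.

Suppose that this image is finite. Since $f$ has at least two critical values, wild inertia gives an element of order $p$ in it. By Jordan's theorem, for large $p$ the image then has a non-trivial normal abelian $p$-subgroup. As $p\nmid d$, its elements lift to commuting diagonalizable matrices. They span an invariant subspace of $\End\,\mathcal F$ which contains the scalars and has dimension between $2$ and $d$. But every non-scalar summand found above has dimension at least $d$. This contradiction proves the proposition. \qed

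The arithmetic monodromy group of $\mathcal F$ normalizes $G$. So it lies in the product of the scalars with $SL_d$ or $Sp_d$, respectively. Hence Frobenius acts trivially on the $G$-invariants of $(\End\,\mathcal F)^{\otimes k}$, whose dimension is $\int_{\mathcal K}|\tr g|^{2k}dg$.

This sheaf has trace function $|S(a;p)|^{2k}$. It is tame at zero and has slopes at most one at infinity, so its Betti numbers are bounded in terms of $n$ and $k$. The asymptotic formula of Theorem \ref{t3} now follows from the trace formula and \cite{weil}. Since $|S(a;p)|\leq n-1$, the convergence of moments implies the convergence in distribution. \qed

\end{document}
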